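# A counterexample to Stahl's conjecture on Padé approximants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stahl conjectured that every function meromorphic in the unit disc and analytic at the origin has a subsequence of diagonal Padé approximants that converges in capacity. We disprove this. On every domain with nonpolar complement, we construct a holomorphic function for which no diagonal subsequence converges in capacity, in measure, or almost everywhere. Thus the hypothesis of the Nuttall–Pommerenke theorem is necessary even for the convergence of a subsequence. The construction adapts the Simon–Totik method of prescribing zeros of orthogonal polynomials block by block.

## 1. Introduction

Let $\Omega\subset\widehat{\mathbb C}$ be a domain containing $0$, and let $f$ be holomorphic in $\Omega$. The Padé approximant $[L/M]$ is the rational function $P/Q$ determined by
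$$\deg P\le L,\qquad \deg Q\le M,\qquad Q\not\equiv0,\qquad Qf-P=O(z^{L+M+1}).$$
Functions $f_n$ converge to $f$ *in measure* (or *in capacity*) in $\Omega$ if, for every compact $X\subset\Omega\cap\mathbb C$ and every $\eta>0$, the area (or logarithmic capacity) of $\{z\in X:|f_n-f|\ge\eta\}$ tends to $0$. Since $\operatorname{area}\le\pi\operatorname{cap}^2$, convergence in capacity implies convergence in measure.

### Previous results

Nuttall [8] and Pommerenke [9] proved that $[n/n]\to f$ in capacity when the complement of $\Omega$ is polar. Rakhmanov [10] proved the converse for the *full* sequence: on any other domain, $[n/n]$ fails to converge in measure for some holomorphic $f$. Lubinsky [4] gave further divergence examples. These results do not exclude convergent subsequences.

Baker, Gammel and Wills [2] conjectured in 1961 that, for $f$ meromorphic in the unit disc $\mathbb D$ and analytic at $0$, some subsequence of $[n/n]$ converges locally uniformly away from the poles. Lubinsky [6] disproved this, and Buslaev [3] gave a counterexample holomorphic in $\mathbb D$.

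Both examples still have subsequences converging in capacity. For the first this follows from [6, Theorem 2.4]. The second is algebraic, so Stahl's theorem [14] applies. The following weaker conjecture therefore remained open.

> **Conjecture (Stahl [13]; see also [6, §8] and [7]).** If $f$ is meromorphic in $\mathbb D$ and analytic at $0$, then some subsequence of $[n/n]$ converges to $f$ in capacity in $\mathbb D$.

In the positive direction, Lubinsky [5] proved a weaker capacity-type property near $0$ for subsequences. Baker [1] proposed a different repair, the *patchwork conjecture*: finitely many subsequences should together give convergence at every point.

### New results

**Theorem 1.** *Let $\Omega\ni0$ be a domain in $\widehat{\mathbb C}$ with nonpolar complement. Let $k\ge2$ and $0<\theta<1$. There exist*

- *a function $f$ holomorphic in $\Omega$,*
- *a constant $c>0$,*
- *probability measures $\omega_1,\dots,\omega_k$ with bounded densities with respect to area and with disjoint compact supports in $\Omega\setminus\{0,\infty\}$,*

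*with the following property. For **every** sufficiently large $n$ there is an index $i(n)\in\{1,\dots,k\}$ such that*
$$\omega_l\{z:|P(z)/Q(z)|\ge e^{cn}\}\ge1-\theta\qquad\text{for all } l\ne i(n)$$
*whenever $P$ and $Q\not\equiv0$ are polynomials of degree at most $n$ and $Qf-P$ vanishes at $0$ to order at least $(2-c)n$.*

In particular, the theorem applies to $P/Q=[n/n]$.

**Corollary 2 (Stahl's conjecture is false).** *There is a function $f$, holomorphic in a neighbourhood of $\overline{\mathbb D}$, such that no subsequence of $[n/n]$ converges to $f$ in $\mathbb D$ in capacity, in measure, or almost everywhere. The same holds for every sequence $[L_\nu/M_\nu]$ with $M_\nu\to\infty$ and $L_\nu/M_\nu\to1$.*

**Corollary 3.** *For a domain $\Omega\ni0$ in $\widehat{\mathbb C}$, the following are equivalent.*

1. *The complement of $\Omega$ is polar.*
2. *For every $f$ holomorphic in $\Omega$, $[n/n]\to f$ in capacity in $\Omega$.*
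3. *For every $f$ holomorphic in $\Omega$, some subsequence of $[n/n]$ converges to $f$ in measure in $\Omega$.*

The implication $3\Rightarrow1$ is new and strengthens Rakhmanov's theorem.

**Corollary 4.** *For every $J\ge1$ there is a function, holomorphic in a neighbourhood of $\overline{\mathbb D}$, such that any $J$ subsequences of $[n/n]$ are all unbounded at each point of a common subset of $\mathbb D$ of positive area.*

So there is no universal bound on the number of subsequences in a patchwork.

### The method

Simon and Totik [12] showed that one can keep the $n$th orthogonal polynomial on the circle and freely prescribe $N-n$ zeros of the $N$th, and they iterated this along a sequence of degrees. In their theorem on limit sets they control all degrees by making each new perturbation so small that the old zeros stay pinned.

Padé denominators are orthogonal polynomials for a non-Hermitian form, and we use both ideas in that setting. At step $j$ we keep an approximant $r_{j-1}$ and prescribe the new poles of a later approximant $r_j$. Each $r_j$ has a cluster of poles at each of $k$ sites in $\Omega$. A step replaces the cluster at one site, while the other clusters stay pinned. Every cluster is eventually cancelled, so the limit is holomorphic.

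The main difficulty is to control the approximants *between* $r_{j-1}$ and $r_j$, because there is no positivity and no $L^2$ extremal property. Section 2 replaces these with an algebraic identity and a winding number estimate. The estimate uses the logarithmic derivative to exploit a small number of distinct zeros, as in the proof of the Mason–Stothers theorem. The cancellation of clusters uses classical interpolation with preassigned poles, in the manner of Runge and Walsh.

From now on we work in a variable $w$ proportional to $1/z$. All $O$-symbols refer to $w\to\infty$.

## 2. Two lemmas on rational functions

**Lemma 5.** *Let $d\ge1$ and $\lambda\ge5$ be integers. Let $r=p/q$ and $E=v/S$ be quotients of polynomials with*
$$\deg q\le d,\qquad \deg v<d,\qquad \deg S=(\lambda-1)d.$$
*Let $F$ be holomorphic at $\infty$ with $F-r-E=O(w^{-3\lambda d})$. Suppose that $2d\le n<2\lambda d$, and that polynomials $P$ and $Q\not\equiv0$ satisfy*
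$$\deg Q\le n,\qquad QF-P=O(w^{d-n-1}).$$
*Then either $P/Q\in\{r,\,r+E\}$, or there are nonzero polynomials $\alpha,\beta$ with $\deg\alpha+\deg\beta<4d$ and*
$$\Bigl(1+\frac{\beta}{\alpha S}\Bigr)\Bigl(\frac PQ-r\Bigr)=E.\tag{1}$$

*Proof.* Put $m=(\lambda-2)d$. Then $E$ and $F-r$ are both $O(w^{-m-1})$. Define the polynomials
$$\alpha=qQ\,(P/Q-r),\qquad \beta=qSQ\,(r+E-P/Q).$$
If one of them is zero, then $P/Q\in\{r,r+E\}$. Assume neither is zero. We have
$$\alpha=qQ(F-r)-q(QF-P),\qquad \beta=qS(QF-P)-qSQ(F-r-E).$$
The subtracted terms are $O(w^{2d-n-1})$ and $O(w^{n-2\lambda d})$ respectively, so both tend to $0$ at infinity. Therefore
$$\deg\alpha\le d+n-m-1,\qquad \deg\beta\le\lambda d+d-n-1.$$
These bounds add up to $4d-2$. Finally, $\alpha S+\beta=qSQE$, which gives (1). ∎

By (1), $P/Q$ is close to $r$ wherever $E$ is very small and $\beta/(\alpha S)$ is not extremely close to $-1$. The next lemma bounds the exceptional set.

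**Lemma 6.** *Let $\omega$ be a probability measure on $\overline{\mathbb D}$ with density at most $D$ with respect to area. Suppose that, for some $B\ge0$,*
$$\int\log|w-\zeta|\,d\omega(w)\ge-B\qquad(\zeta\in\mathbb C).\tag{2}$$
*Let $t$ be a rational function with at most $\nu$ distinct zeros and poles in $\mathbb C$ altogether. Suppose that, counting multiplicity, $t$ has more poles in $|w|<1/2$ than zeros in $|w|\le1$. Then, for $0<\eta\le1/2$,*
$$\omega\{|1+t|\le\eta\}\le\frac{2(B+5)\nu}{\log(1/\eta)}+4\pi D\eta\deg t.$$

*Proof.* Put $\ell_\zeta(w)=w-\zeta$ for $|\zeta|\le2$, and $\ell_\zeta(w)=2(w-\zeta)/|\zeta|$ for $|\zeta|>2$. On $\overline{\mathbb D}$ we always have $|\ell_\zeta|\le3$, and we have $|\ell_\zeta|\ge1$ if $|\zeta|>2$.

Write $t'/t=AU/V$, where $A\ne0$ is a constant, $U$ and $V$ are products of at most $\nu$ factors $\ell_\zeta$, and $V$ vanishes exactly at the finite zeros and poles of $t$. Then
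$$|U|,|V|\le3^\nu\ \text{ on }\overline{\mathbb D},\qquad \int\log|U|\,d\omega\ge-B\nu.$$

We first bound $|A|$ from below. Consider the monic polynomial $\prod(x-|\zeta|)$, where $\zeta$ runs over the zeros of $V$ with $|\zeta|\le2$. The interval $[1/2,1]$ has capacity $1/8$, so this polynomial has modulus at least $8^{-\nu}$ at some $x\in[1/2,1]$. Hence $|V|\ge8^{-\nu}$ on the circle $|w|=x$.

By hypothesis, $t$ has nonzero winding number on this circle. So $|t'/t|\ge1/x\ge1$ at some point of it, and therefore $|A|\ge24^{-\nu}$.

It follows that $|t'/t|\ge72^{-\nu}|U|$ on $\overline{\mathbb D}$, and the right side is at most $1$. Thus
$$\int\log^+|t/t'|\,d\omega\le(B+\log72)\nu\le(B+5)\nu.$$
Markov's inequality gives
$$\omega\{|t'/t|\le\sqrt\eta\}\le\frac{2(B+5)\nu}{\log(1/\eta)}.$$

On the remaining set $X=\{|1+t|\le\eta,\ |t'/t|>\sqrt\eta\}$ we have $|t|\ge1/2$, so $|t'|^2\ge\eta/4$. The map $t$ is at most $(\deg t)$-to-one and sends $X$ into a disc of radius $\eta$. Hence
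$$\frac\eta4\operatorname{area}(X)\le\int_X|t'|^2\,d\!\operatorname{area}\le\pi\eta^2\deg t,$$
and $\omega(X)\le4\pi D\eta\deg t$. ∎

## 3. The sites

### Standard potential theory

We use the following facts from [11, Chapters 3 and 5]. Let $X\subset\mathbb C$ be compact and nonpolar.

The energy $I(\mu)=\iint\log|x-y|^{-1}d\mu(x)\,d\mu(y)$ is weak\* lower semicontinuous on the probability measures on $X$. It has a unique minimizer $\mu_X$, and $I(\mu_X)=\log(1/\operatorname{cap}X)$. The measure $\mu_X$ is supported on $\partial X$ and does not charge polar sets. The function
$$G_X(w)=\int\log|w-\zeta|\,d\mu_X(\zeta)-\log\operatorname{cap}X$$
is upper semicontinuous and nonnegative. It vanishes on $X$ outside a polar set (Frostman).

A polynomial $T$ of degree $d$ satisfies $|T(w)|\le\|T\|_Xe^{dG_X(w)}$ on $\mathbb C$ (Bernstein–Walsh). If $T$ is monic, then $\|T\|_X\ge(\operatorname{cap}X)^d$.

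A *Fekete polynomial* of degree $d\ge2$ for $X$ is a monic polynomial whose $d$ zeros lie in $X$ and maximize the product of their mutual distances. For Fekete polynomials, $\|T\|_X^{1/d}\to\operatorname{cap}X$ as $d\to\infty$.

We also need the following lower bound for a Fekete polynomial:
$$|T(w)|\ge d^{-1}\operatorname{dist}(w,X)\,(\operatorname{cap}X)^{d-1}.\tag{3}$$
To prove it, let $\zeta$ be a zero of $T$. The monic polynomial $T(w)/(w-\zeta)$ attains its maximum modulus on $X$ at $\zeta$, so $|T'(\zeta)|\ge(\operatorname{cap}X)^{d-1}$. Now (3) follows from the partial fraction expansion of $1/T$.

### Choice of sites and constants

Fix $\Omega$, $k$ and $\theta$ as in Theorem 1. Put $w=\sigma/z$, with $\sigma>0$ so small that the nonpolar compact set
$$K=\{\sigma/z:z\in\widehat{\mathbb C}\setminus\Omega\}$$
lies in $|w|\le1/8$. Let $\mu=\mu_K$.

Since $\mu$ has no atoms, its support contains distinct nonzero points $a_1,\dots,a_k$. Choose $0<\varepsilon<1/8$ such that the points $0,a_1,\dots,a_k$ are at mutual distance at least $5\varepsilon$. Put
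$$\Delta_i=\{|w-a_i|<2\varepsilon\},\qquad K_i=K\cap\{|w-a_i|\le\varepsilon\},\qquad \kappa_i=\operatorname{cap}K_i.$$
The discs $\Delta_i$ are disjoint and lie in $0<|w|<1/2$. We have $\tau:=\min_i\mu(K_i)>0$, and so $0<\kappa_i\le\varepsilon$. Write $G_i=G_{K_i}$.

**Lemma 7.** *There is $b\in(0,1)$ such that, for every $\gamma>0$ and every $i$, the open set*
$$N_i(\gamma)=\{w\in\Delta_i\setminus K:G_i(w)<\gamma\}$$
*contains a compact set of capacity at least $8b$.*

*Proof.* For $0<\delta\le1/8$, let $\mu_\delta$ be the equilibrium measure of the closed $\delta$-neighbourhood of $K$. Then $\mu_\delta(K)=0$ and $I(\mu_\delta)\le I(\mu)$. Every weak\* limit point of $\mu_\delta$ as $\delta\to0$ is a probability measure on $K$ with energy at most $I(\mu)$. By uniqueness, $\mu_\delta\to\mu$.

The open set $\{w\in\Delta_i:G_i(w)<\gamma\}$ contains $K_i$ apart from a polar set, so its $\mu$-measure is at least $\tau$. For small $\delta$, its $\mu_\delta$-measure therefore exceeds $\tau/2$. Since $\mu_\delta(K)=0$, there is a compact set $Y\subset N_i(\gamma)$ with $\mu_\delta(Y)\ge\tau/2$.

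The logarithmic kernel is positive on the support of $\mu_\delta$. Hence
$$\log\frac1{\operatorname{cap}Y}\le I\Bigl(\frac{\mu_\delta|_Y}{\mu_\delta(Y)}\Bigr)\le\frac{4I(\mu)}{\tau^2}.$$
Take $b=\frac18\exp(-4I(\mu)/\tau^2)$. ∎

Because $b$ does not depend on $\gamma$, we can choose the constants in the following order. Put $B=\frac12+\log(1/b)$. Choose an integer $\lambda\ge5$ such that
$$\frac{12(B+5)}{(\lambda-2)\log2}\le\frac\theta2.\tag{4}$$
Then put
$$\gamma=\frac{\log2}{4\lambda^{k+1}}.\tag{5}$$

### The measures

Take compact sets $Y_i\subset N_i(\gamma)$ with $\operatorname{cap}Y_i\ge8b$. Take open sets $O_i\supset Y_i$ with $\overline{O_i}\subset N_i(\gamma)$. Let $\Phi_i$ be a Fekete polynomial of degree $s$ for $Y_i$. By (3), we can fix $s\ge2$ so large that $|\Phi_i|>(5b)^s$ outside $O_i$, for every $i$.

Choose $\rho\in[(4b)^s,(5b)^s]$ that is not the modulus of a critical value of any $\Phi_i$. Put
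$$\Gamma_i=\{|\Phi_i|=\rho\},\qquad W_i=\{|\Phi_i|\le b^s\}.$$
Then $\Gamma_i$ is the smooth boundary of the compact set $\{|\Phi_i|\le\rho\}\subset O_i$, and this set contains $W_i$.

Let $\omega_i$ be the measure on $W_i$ with density $|\Phi_i'|^2/(\pi sb^{2s})$. These densities are bounded by some constant $D$. Since $\Phi_i$ maps $W_i$ onto the disc $|y|\le b^s$ with multiplicity $s$, each $\omega_i$ is a probability measure.

For $\zeta\in\mathbb C$, the product of $|w-\zeta|$ over the solutions of $\Phi_i(w)=y$ equals $|\Phi_i(\zeta)-y|$. Therefore
$$\int\log|w-\zeta|\,d\omega_i(w)=\frac1{\pi sb^{2s}}\int_{|y|\le b^s}\log|\Phi_i(\zeta)-y|\,d\!\operatorname{area}(y)\ge\log b-\frac1{2s}.$$
For the inequality, note that the mean of $\log|\Phi_i(\zeta)-y|$ over a circle $|y|=x$ is at least $\log x$. Thus every $\omega_i$ satisfies (2) with our constant $B$.

## 4. The function

### Definition

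For $j\ge1$, let $\iota(j)\in\{1,\dots,k\}$ be congruent to $j$ modulo $k$. This is the site visited at step $j$. Put
$$d_j=s\lambda^j,\qquad m_j=(\lambda-2)d_j,\qquad g_j=\frac{(2b)^{d_j}}{\Phi_{\iota(j)}^{\,d_j/s}},$$
and set $g_j=0$ for $j\le0$. The function $g_j$ is the $j$th cluster of poles. For $j\ge1$ and $i=\iota(j)$,
$$|g_j|\ge2^{d_j}\ \text{ on }W_i,\qquad |g_j|\le2^{-d_j}\ \text{ on }\Gamma_i\text{ and outside }O_i.\tag{6}$$

Let $T_j$ be a Fekete polynomial of degree $d_j$ for $K_i$. Put
$$Z_j=T_j^{\lambda-2},\qquad u_j=g_j-g_{j-k}.$$
So $\deg Z_j=m_j$. By polynomial division,
$$Z_ju_j=H_j+R_j,\qquad R_j=\frac{v_j}{\Phi_i^{\,d_j/s}},$$
where $H_j$ and $v_j$ are polynomials and $\deg v_j<d_j$. Define
$$S_j=Z_j\Phi_i^{\,d_j/s},\qquad E_j=\frac{R_j}{Z_j}=\frac{v_j}{S_j},\qquad h_j=E_j-u_j=-\frac{H_j}{Z_j}.$$
The following properties are immediate.

- The function $h_j$ vanishes at $\infty$, and all its poles lie in $K$.
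- $E_j=O(w^{-m_j-1})$.
- The polynomial $S_j$ has degree $(\lambda-1)d_j$. It has at most $d_j+s\le2d_j$ *distinct* zeros, all in $|w|<1/2$.

Put $r_j=E_1+\dots+E_j$. The sum of the $u_j$ telescopes, so
$$r_j=(h_1+\dots+h_j)+(g_{j-k+1}+\dots+g_j).\tag{7}$$
The polynomial $S_1\cdots S_j$ is a denominator for $r_j$. Its degree is $d_{j+1}-d_1\le d_{j+1}$.

### Estimates

**Lemma 8.** *The series $F=\sum_{j\ge1}h_j$ converges locally uniformly on $\widehat{\mathbb C}\setminus K$, and*
$$F-r_j=O(w^{-m_{j+1}-1}).\tag{8}$$
*For all large $j$ and all $l\ne\iota(j)$, we have on $W_l$*
$$|E_j|\le2^{-m_j},\qquad |r_{j-1}|\ge2^{d_{j-k}}-C,\tag{9}$$
*where $C$ is independent of $j$.*

*Proof.* Let $j>k$ be large. Put $i=\iota(j)$ and $\xi_j=2^{-d_{j-k}/2}$. Constants $C$ do not depend on $j$.

*A bound for $R_j$.* On $\Gamma_i$ we have $G_i<\gamma$. For large $j$ we also have $\|T_j\|_{K_i}\le(\kappa_ie^\gamma)^{d_j}$. Since $m_j\le\lambda^{k+1}d_{j-k}$, the Bernstein–Walsh inequality and (5) give
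$$|Z_j|\le\kappa_i^{m_j}e^{2\gamma m_j}\le\kappa_i^{m_j}\xi_j^{-1}\qquad\text{on }\Gamma_i.$$
By (6), $|u_j|\le2\xi_j^2$ on $\Gamma_i$ and outside $O_i$. For $w\notin O_i$, Cauchy's formula gives
$$R_j(w)=\frac1{2\pi\mathrm i}\oint_{\Gamma_i}\frac{Z_j(\zeta)u_j(\zeta)}{w-\zeta}\,d\zeta.$$
The contour is fixed and has positive distance from the complement of $O_i$. Hence
$$|R_j(w)|\le C\kappa_i^{m_j}\xi_j\qquad(w\notin O_i).\tag{10}$$

*Convergence.* Let $\delta>0$ be smaller than the distance from $K$ to $\overline{O_1}\cup\dots\cup\overline{O_k}$, and let $X_\delta=\{w:\operatorname{dist}(w,K)\ge\delta\}$. Since $\kappa_i\le1$, inequality (3) gives
$$|Z_j|\ge(\delta/d_j)^{\lambda-2}\kappa_i^{m_j}\qquad\text{on }X_\delta.$$
Together with (10), this yields
$$|h_j|\le|E_j|+|u_j|\le C(d_j/\delta)^{\lambda-2}\xi_j+2\xi_j^2\qquad\text{on }X_\delta\setminus O_i.$$
This set contains $\partial O_i$, and $h_j$ is holomorphic near $\overline{O_i}$. By the maximum principle, the same bound holds on all of $X_\delta$. The bounds are summable because $d_j=\lambda^kd_{j-k}$. As $\delta$ can be arbitrarily small, the series converges locally uniformly on $\widehat{\mathbb C}\setminus K$.

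*Proof of (8).* By (6) and (7), $r_j\to F$ uniformly on $|w|\ge1$. So $F-r_j=E_{j+1}+E_{j+2}+\cdots$ with uniform convergence there. Comparing Laurent coefficients gives (8).

*Proof of (9).* Let $l\ne i$. The set $W_l\subset\Delta_l$ is disjoint from $O_i$, and its distance from $K_i$ is at least $2\varepsilon\ge2\kappa_i$. Hence $|Z_j|\ge(2\kappa_i)^{m_j}$ on $W_l$. By (10),
$$|E_j|\le C\xi_j2^{-m_j}\le2^{-m_j}\qquad\text{on }W_l$$
for large $j$.

Finally, consider formula (7) for $r_{j-1}$. The partial sums of $\sum h_j$ are uniformly bounded on $W_l$. Exactly one of the clusters $g_{j-k},\dots,g_{j-1}$ belongs to site $l$. By (6), its modulus on $W_l$ is at least $2^{d_{j-k}}$, and each of the others has modulus at most $1$ there. This gives the second inequality in (9). ∎

## 5. Proof of Theorem 1

Let $f(z)=F(\sigma/z)$, which is holomorphic in $\Omega$, and let $c=\gamma$. The compact sets $W_i$ avoid $K$, $0$ and $\infty$. So the measures $\omega_i$, transported to the $z$-plane, have bounded densities and disjoint compact supports in $\Omega\setminus\{0,\infty\}$. We continue to work in the $w$-plane.

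Given a large $n$, let $j$ be determined by $2d_j\le n<2d_{j+1}$. Put
$$i(n)=\iota(j),\qquad d=d_j,\qquad m=m_j=(\lambda-2)d.$$

Let $P$ and $Q$ be as in the theorem. Since $c\le1/(2\lambda)$, we have $cn<d$. So $Qf-P$ vanishes at $0$ to order at least $2n-d+1$. The polynomials $P^*(w)=w^nP(\sigma/w)$ and $Q^*(w)=w^nQ(\sigma/w)$ therefore have degree at most $n$ and satisfy
$$Q^*F-P^*=O(w^{d-n-1}).$$

We apply Lemma 5 with $r=r_{j-1}$, $E=E_j$ and $S=S_j$. Its hypotheses hold because $r_{j-1}$ has a denominator of degree at most $d$, and because $m_{j+1}=(\lambda-2)\lambda d\ge3\lambda d$ in (8).

Fix $l\ne i(n)$. We claim that
$$\omega_l\{|P^*/Q^*-r_{j-1}|\le1\}\ge1-\theta.\tag{11}$$
If $P^*/Q^*$ equals $r_{j-1}$ or $r_{j-1}+E_j$, this follows from (9).

Otherwise (1) holds. Put $t=\beta/(\alpha S_j)$, where $\deg\alpha+\deg\beta<4d$. This function has the following properties.

- It has at most $6d$ distinct finite zeros and poles, since $S_j$ has at most $2d$ distinct zeros.
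- Its degree is at most $(\lambda+3)d$.
- It has more poles in $|w|<1/2$ than zeros in $|w|\le1$. Indeed, $S_j$ has $(\lambda-1)d\ge4d>\deg\beta$ zeros in $|w|<1/2$, and cancelling any of them also removes a zero of $\beta$.

Lemma 6 with $\eta=2^{-m}$ gives
$$\omega_l\{|1+t|\le2^{-m}\}\le\frac{12(B+5)}{(\lambda-2)\log2}+4\pi D(\lambda+3)d\,2^{-(\lambda-2)d}.$$
By (4), the right side is at most $\theta$ for large $j$, independently of $P$ and $Q$. Almost everywhere on the rest of $W_l$, (1) and (9) give
$$|P^*/Q^*-r_{j-1}|=\frac{|E_j|}{|1+t|}\le1.$$
This proves (11).

By (9) and (11), on a set of $\omega_l$-measure at least $1-\theta$ we have, for large $j$,
$$|P^*/Q^*|\ge2^{d_{j-k}}-C-1\ge2^{d_{j-k}/2}.$$
Since $n<2\lambda^{k+1}d_{j-k}$, (5) gives $2^{d_{j-k}/2}\ge e^{cn}$. As $P^*(w)/Q^*(w)=P(z)/Q(z)$, the theorem follows. ∎

## 6. Proofs of the corollaries

Let $f$ be given by Theorem 1. Let $f_\nu=[L_\nu/M_\nu]$, where $M_\nu\to\infty$ and $L_\nu/M_\nu\to1$, and put $n_\nu=\max(L_\nu,M_\nu)$. For large $\nu$ we have $L_\nu+M_\nu+1\ge(2-c)n_\nu$, so the theorem applies to $f_\nu$.

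Choose an index $i$ that occurs as $i(n_\nu)$ infinitely often, and call it the *index of the sequence*. For every $l\ne i$, the sets
$$\{z\in\operatorname{supp}\omega_l:|f_\nu(z)|\ge e^{cn_\nu}\}$$
have $\omega_l$-measure at least $1-\theta$ for infinitely many $\nu$. This has two consequences.

**(a)** Since $\omega_l$ has bounded density, infinitely many of these sets have area greater than a fixed positive number. Since $f$ is bounded on $\operatorname{supp}\omega_l$, the sequence $f_\nu$ does not converge to $f$ in measure, and hence not in capacity.

**(b)** The points lying in infinitely many of these sets form a set of $\omega_l$-measure at least $1-\theta$. The sequence $f_\nu$ is unbounded at each such point.

*Proof of Corollary 2.* Apply Theorem 1 with $\Omega=\mathbb D$, $k=2$ and $\theta=1/2$. Choose $x<1$ such that both supports lie in $|z|<x$. The function $f(xz)$ is holomorphic in $|z|<1/x$, and its Padé approximants are those of $f$ evaluated at $xz$. The rescaled supports lie in $\mathbb D$, so (a) and (b) give the result. ∎

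*Proof of Corollary 3.* The implication $1\Rightarrow2$ is the Nuttall–Pommerenke theorem [9], and $2\Rightarrow3$ is immediate. If 1 fails, then Theorem 1 and (a) show that 3 fails. ∎

*Proof of Corollary 4.* Apply Theorem 1 with $\Omega=\mathbb D$, $k=J+1$ and $\theta=1/(2J)$, and rescale as in the proof of Corollary 2. Given $J$ subsequences, choose $l$ different from all of their indices. By (b), they are simultaneously unbounded on a set of $\omega_l$-measure at least $1-J\theta=1/2$. This set has positive area. ∎

**What remains open.** The divergence sets constructed here stay away from the origin, so we do not decide whether some subsequence always converges in a sufficiently small neighbourhood of $0$. The function in Corollary 4 depends on $J$, so that corollary does not disprove the patchwork conjecture itself.
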